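\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\di}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\Le}{\mathcal L}
\newcommand{\He}{\mathcal H}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Exa}[Thm]{Example}

\begin{document}
\title[Compactness without Stein neighborhoods]{Compactness in the $\db$-Neumann problem without a Stein neighborhood basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show, in every dimension $n\ge2$, that compactness of the $\db$-Neumann operator implies neither the existence of a Stein neighborhood basis nor Diederich--Forn\ae ss index one. For $n\geq3$ we locate the gain at which these implications begin to hold.
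\vskip0.2cm
\noindent
MSC: 32W05, 32T20, 32T35
\end{abstract}
\maketitle

\section{Compactness estimates and Stein neighborhoods in $\C^n$}
\label{s1}
The boundary of a smooth bounded pseudoconvex domain $\Omega\subset\C^n$ has property (P) when
\begin{equation}
\label{P}
\text{for every $M$ there is a smooth $\lambda$ near $b\Omega$ with $0\le\lambda\le1$, $(\lambda_{j\bar k})\geq M$.}
\end{equation}
This has one analytic and two geometric consequences. The $\db$-Neumann operators $N_q$ are compact (Catlin \cite{C84}), and hence exactly regular, that is, bounded on every Sobolev space $W^s$, $s\ge0$ (Kohn and Nirenberg \cite{KN65}). The closure $\bar\Omega$ has a basis of Stein neighborhoods (Sibony \cite{Si87}). Finally, the Diederich--Forn\ae ss index is $1$ (see Harrington \cite{H17}). The index is the supremum of the $\eta\in(0,1)$ such that $-(-\rho)^\eta$ is plurisubharmonic in $\Omega$ near $b\Omega$ for some smooth defining function $\rho$.

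Do the geometric consequences already follow from the analytic one? For Stein neighborhoods the problem was raised by Straube in \cite[Section 2.1]{S06}. For the index it is tied to the converse of the theorem of Liu and Straube \cite{LS22}, by which index $1$ implies exact regularity in $\C^2$. The classical examples point to a positive answer. The worm domains of \cite{DF77b}, which lack both geometric properties, are irregular (\cite{B92}, \cite{Ch96}), and on smooth Hartogs domains in $\C^2$ compactness is equivalent to (P) (\cite{CF05}).

We prove that the answer is negative, and we measure by how much. Write $\delta$ for the distance to $b\Omega$ and $Q(u)=\|\db u\|^2+\|\db^*u\|^2$. For a nondecreasing $g:\R\to[1,\infty)$, consider the estimate
\begin{equation}
\label{gest}
\int_\Omega g\Big(\log\frac1\delta\Big)|u|^2\lesssim Q(u),\qquad u\in\operatorname{Dom}\db\cap\operatorname{Dom}\db^*.
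\end{equation}
The operator $N_q$ is compact exactly when \eqref{gest} holds on $(0,q)$-forms for some unbounded $g$ (see Section~\ref{s3}). Our first result says that compactness puts no restriction on a transversal hyperplane section.

\begin{Thm}
\label{t1}
Let $D\subset\C^{n-1}$ be any smooth bounded pseudoconvex domain, and let $g(s)=o(s)$ as $s\to+\infty$. There is a smooth bounded pseudoconvex domain
$$
\Omega=\{(z,w)\in D\times\C:\ |w|^2<e^{-\varphi(z)}\}
$$
on which \eqref{gest} holds, and $N_q$ is compact, for every $q\geq1$. Its boundary meets $\{w=0\}$ transversally along $bD$ and is strictly pseudoconvex elsewhere.
\end{Thm}

The proof, given in Section~\ref{s4} with all the others, has one elementary step, Lemma~\ref{l2}, which parallels the device by which Khanh, Pinton and Zampieri \cite{KPZ}, following Kohn \cite{K05}, estimate the system $\{\bar L,\bar z^kL\}$. When $\bar Lu$ is under control, a holomorphic factor can be removed from an estimate by commuting it with $L$. Each power of the factor costs the reciprocal of the natural radius in that variable, which at type $2m$ is $\frac1{2m}$ derivatives. Here the factor is $w$ and the radius is $e^{-\varphi/2}$. We choose $\varphi$ so that $w$ is a multiplier whose gain exceeds the loss $e^{\varphi/2}$ by an unbounded amount. What remains is a compactness estimate across $\{w=0\}$, whatever $bD$ may be.

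\begin{Cor}
\label{c1}
Let $n\geq3$, $\eta>0$ and $g(s)=o(s)$. There is a smooth bounded pseudoconvex $\Omega\subset\C^n$ on which \eqref{gest} holds and every $N_q$ is compact, while $\bar\Omega$ has no Stein neighborhood basis and the Diederich--Forn\ae ss index is less than $\eta$.
\end{Cor}

\begin{Exa}
Let $\rho$ be a defining function of $D$ with $-(-\rho)^\eta$ plurisubharmonic on $D$ for some $\eta>0$, and multiply it by a small constant. For $g(s)\sim\sqrt s$ the proof, with $F(s)=s^2$ in \eqref{F}, gives the domain
$$
|w|^2<\exp\Big(-(1+|z|^2)\sqrt{\log(1/|\rho(z)|)}\Big).
$$
If $D$ is a sufficiently twisted worm, this is a counterexample in $\C^3$ to both implications. If $D$ is convex with a flat face, then $b\Omega$ contains a complex manifold of dimension $n-2$. This is the largest dimension which compactness of $N_1$ allows (\cite{SS06}).
\end{Exa}

The rate $o(s)$ cannot be replaced by any superlinear one.

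\begin{Thm}
\label{t2}
Let $\Omega\subset\C^n$ be smooth, bounded and pseudoconvex. If \eqref{gest} holds on $(0,1)$-forms with $g(s)/s\to\infty$, then $b\Omega$ has property (P). In particular $\bar\Omega$ has a Stein neighborhood basis and the Diederich--Forn\ae ss index is $1$.
\end{Thm}

If $\delta^{-1}$ is counted as one derivative, the dividing line for $n\geq3$ is thus a gain of the square root of a logarithm. We do not decide the borderline case $g(s)\sim s$.

\vskip0.2cm
The closest earlier result is due to Wang, Yuan and Zhang \cite{WYZ26}. They construct a smooth bounded pseudoconvex complete Reinhardt domain in $\C^3$ with $N_1$ compact and an analytic disc in the boundary. The discovery that a disc need not obstruct compactness is theirs, and it prompted Theorem~\ref{t1}. A smooth pseudoconvex complete Reinhardt domain has a Stein neighborhood basis, formed by its dilates, so their example leaves Straube's problem open. Our $\varphi$ may be seen as Kohn's weight $t|z|^2$ of \cite{K73} with $t$ tending to infinity at $bD$. As for Theorem~\ref{t2}, the passage from an estimate to plurisubharmonic weights through the Bergman kernel appears in Khanh and Zampieri \cite{KZ12}. They assume a superlogarithmic gain, which corresponds to $g(s)/s^2\to\infty$. In the next section we combine the twisting of Diederich and Forn\ae ss \cite{DF77b} (see also \cite{BF78}) with the perforated sets and Aharonov--Bohm fluxes of Christ and Fu \cite{CF05}.

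\section{Compactness and Stein neighborhoods in $\C^2$}
\label{s2}
In $\C^2$ a disc in the boundary excludes compactness, so the annulus of the worm cannot be kept and a different construction is needed. We perforate a worm by a dense family of holes of small total capacity. The obstructions of the worm survive, because the holes are small. Compactness comes from the holonomies around the holes, which do not commute: $2m$ holes give $m^2$ commutators, and each commutator acts on its own range of frequencies.

Let $z=x+iy$ vary in $\C/i\Z$, and regard $(\C/i\Z)\times\C$ as an open subset of $\C^2$ through $(z,w)\mapsto(e^{2\pi z},w)$. Fix a large integer $k_0$ and put, for $k\geq k_0$,
$$
m_k=k^{10},\qquad n_k=\big\lceil\sqrt{2(m_{k+1}-m_k)}\,\big\rceil,\qquad d_k=k^{-12},\qquad r_k=e^{-k^9}.
$$
The holes of generation $k$ are defined by induction. Cut $\{|x|<4\}$ into $8k^2$ squares of side $1/k$. Call a square \emph{free} if the earlier holes cover at most half of its area. In each free square choose $2n_k$ disjoint closed discs of radius $d_k$, the \emph{collars}. They are to avoid all earlier holes and the collars of generations $k-1$ and $k-2$. The \emph{holes} are the concentric open discs of radius $r_k$. Generation $k$ has $O(k^7)$ holes. Hence, apart from the earlier holes themselves, the area forbidden to a center is $O(k^8d_k)=o(k^{-2})$, and the choice is possible.

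In each free square we declare $n_k$ holes to be of the first kind and $n_k$ of the second, and give them respectively the masses
$$
2^{-m_k-i}\quad(0\le i<n_k),\qquad 2^{-m_k-n_kj}\quad(0\le j<n_k).
$$
Fix a smooth function which is positive on the open unit disc and zero outside. Translate and rescale it to each hole, so that its integral is the mass of the hole. Let $\mu_1$ and $\nu$ be the sums of these bumps over the holes of the first and second kind, and put $\mu=\mu_1+10\nu$. Since $2^{-m_k}$ decays faster than any power of $r_k$, the functions $\mu$ and $\nu$ are smooth, and tend to $0$ in $C^\infty$ as $k_0\to\infty$.

On $\{|x|\le5\}$ we solve, with $h=x$ and $\psi=0$ on the boundary,
\begin{equation}
\label{hpsi}
\Delta h=\nu,\qquad \mathcal P\psi:=\Delta\psi+2(h_x\psi_y-h_y\psi_x)+|\nabla h|^2\psi=\mu.
\end{equation}
For $h=x$ the Dirichlet eigenvalues of $\mathcal P$ are $(1+2\pi il)^2-(\pi j/10)^2\neq0$, where $l\in\Z$, $j\geq1$. So \eqref{hpsi} is solvable for large $k_0$, and $h-x$, $\psi$ are smooth and as small as we wish in $C^2$. Write
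$$
we^{-ih}=t+i\sigma,\qquad \chi=x^2+|w|^2-16,\qquad \rho=\psi-\sigma+\Theta,
$$
where $\Theta=Me^{-1/\chi}$ for $\chi>0$ and $\Theta=0$ for $\chi\le0$. Here $M$ is a large regular value of $(\sigma-\psi)e^{1/\chi}$ on $\{0<\chi<1\}$. Let $\Omega$ be the component of $\{\chi<\frac14,\ \rho<0\}$ which contains $\{x^2+t^2\le12,\ \psi<\sigma\le1\}$.

\begin{Thm}
\label{t3}
For large $k_0$, $\Omega$ is a smooth bounded pseudoconvex domain in $\C^2$ on which $N_1$ is compact. Its closure has no Stein neighborhood basis, and its Diederich--Forn\ae ss index is less than $1$.
\end{Thm}

In particular the converse of the theorem of Liu and Straube is false in $\C^2$. In contrast with Corollary~\ref{c1}, we do not claim that the index can be made small.

\section{Preliminaries}
\label{s3}
We write $\Le f(\xi)=\sum f_{j\bar k}\xi_j\bar\xi_k$ and $\di f\cdot\xi=\sum f_j\xi_j$, and identify a $(0,1)$-form with the vector of its coefficients. The array of all $\di/\di\bar z_j$ derivatives of $u$ is $\bar\nabla u$. For $\phi\in C^\infty(\bar\Omega)$, we denote by $\|\cdot\|_\phi$ and $Q_\phi$ the norm and the form $Q$ with weight $e^{-\phi}$.

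We use the following facts from \cite[Chapter 2]{S10}. Forms smooth on $\bar\Omega$ are dense in the domain of $Q_\phi$, so estimates need only be proved for these. For such $(0,1)$-forms
\begin{equation}
\label{MKH}
Q_\phi(u)=\int_\Omega\big(|\bar\nabla u|^2+\Le\phi(u)\big)e^{-\phi}+\int_{b\Omega}\Le\rho(u)\,e^{-\phi}\frac{dS}{|\nabla\rho|}.
\end{equation}
In every degree $q\ge1$ one has $\|u\|^2+\|\bar\nabla u\|^2\lesssim Q(u)$. Moreover
\begin{equation}
\label{tw}
\int_\Omega e^b\lambda|u|^2\le Q(u)
\end{equation}
if $b\le0$ is smooth on $\bar\Omega$ and $\Le b(\xi)\geq\lambda|\xi|^2\geq0$ on the support of $u$.

If \eqref{gest} holds with $g$ unbounded, the forms with $Q(u)\le1$ have uniformly small mass near $b\Omega$. Interior ellipticity and Rellich's lemma then make them precompact in $L^2$, which is compactness of $N_q$. Conversely, precompactness gives $s_j\to\infty$ such that their mass on $\{\delta<e^{-s_j}\}$ is at most $2^{-j}$. Then \eqref{gest} holds with $g(s)=1+\#\{j:s_j<s\}$.

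The first lemma produces multipliers.

\begin{Lem}
\label{l1}
Let $b\in C^\infty(\Omega)$ satisfy $-1\le b\le0$ and $\Le b(\xi)\geq\lambda|\xi|^2$, with $\lambda\geq0$ continuous on $\Omega$. Then $\int\lambda|u|^2\lesssim Q(u)$ in every degree $q\geq1$.
\end{Lem}
\begin{proof}
By a fixed partition of unity we may assume that $u$ is supported near a boundary point, with outer normal $e$. The function $b(\cdot-\eps e)$ is smooth near the support of $u$, up to the boundary. Apply \eqref{tw} to it and let $\eps\to0$, using Fatou's lemma.
\end{proof}

The second removes a holomorphic factor. It is a Poincar\'e-type inequality, which we prove by the commutator step in the proof of \cite[Theorem 1.1]{KPZ}, carried out on a single disc.

\begin{Lem}
\label{l2}
For $v$ smooth on the disc $|w|\le R$, and with $L^2$ norms on this disc,
$$
\|v\|^2\lesssim R^{-2}\|wv\|^2+R^2\|\di_{\bar w}v\|^2.
$$
\end{Lem}
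\begin{proof}
We may take $R=1$. Let $v_0=\zeta v$, where $\zeta$ is a cut-off in the unit disc equal to $1$ for $|w|\le\frac12$. Since $\|\di_wv_0\|=\|\di_{\bar w}v_0\|$,
$$
\|v_0\|^2=([\di_w,w]v_0,v_0)=-(wv_0,\di_{\bar w}v_0)-(w\di_wv_0,v_0)\le2\|wv_0\|\,\|\di_{\bar w}v_0\|.
$$
Now use $|\di_{\bar w}v_0|\lesssim|\di_{\bar w}v|+|wv|$ and $|v-v_0|\lesssim|wv|$.
\end{proof}

For Theorem~\ref{t2} we have to solve $\db$ with weights which are far from plurisubharmonic. Fix a defining function $\rho\geq-\frac1{10}$ and a real $m\in C^\infty(\C^n)$ with $m\geq1$ on $\bar\Omega$. For $p\in\Omega$ and small $\eps>0$ put
\begin{gather*}
\ell=-\log(\eps-\rho),\qquad r=|\log\eps|^{-2/3},\qquad S=(|z-p|^2+r^2)^{1/2},\\
\vartheta=S/r+(n+2)\log(|z-p|^2+\eps^4),\qquad \phi=m\ell+\vartheta.
\end{gather*}
Cover $b\Omega$ by finitely many small open sets $U'\Subset U$ of the following kind. Near $\bar U$ we have $\Omega=\{d>0\}$, where $d$ is smooth and $d(z+se)=d(z)-s$ for a constant unit vector $e$.

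\begin{Lem}
\label{l3}
Under the hypothesis of Theorem~\ref{t2}, there is $\eps(m)>0$ such that $\|u\|_\phi^2\le Q_\phi(u)$ on $(0,1)$-forms, for all $\eps<\eps(m)$ and all $p\in\Omega$.
\end{Lem}
\begin{proof}
Constants may depend on $m$, but not on $\eps$ or $p$. In $U$ let $u'$ be the orthogonal projection of $u$ on $\{\xi:\di d\cdot\xi=0\}$, and let $\lambda(u)=-\Le d(u')$. The level sets of $d$ are translates of $b\Omega$, so $\lambda(u)\geq0$. Since $-\rho/d$ is smooth and positive,
\begin{gather*}
|u-u'|\lesssim|\di\rho\cdot u|+|\rho||u|,\\
\Le\rho(u)=\frac{|\rho|}{d}\lambda(u)+O\big(|u||\di\rho\cdot u|+|\rho||u|^2\big).
\end{gather*}
Also $\Le\ell(u)=\Le\rho(u)/(\eps-\rho)+|\di\ell\cdot u|^2$. So for a large $C_0$ the form $A(u)=\Le\ell(u)+C_0|u|^2$ satisfies $A(u)\geq\frac12|\di\ell\cdot u|^2+|u|^2$ on $\Omega$, and
\begin{equation}
\label{A}
\frac{\lambda(u)}{\eps+d}+e^{2\ell}|u-u'|^2\lesssim A(u)\qquad\text{on }U\cap\Omega.
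\end{equation}
Put $\omega=1/(rS)$. Then $\Le\vartheta(u)\geq\frac14\omega|u|^2$ and $\Le(m\ell)(u)\geq\frac12A(u)-C\ell|u|^2$. Define $I=\int\ell|u|^2e^{-\phi}$ and
$$
E=I+\int_\Omega\big(|\bar\nabla u|^2+A(u)+\omega|u|^2\big)e^{-\phi}+\int_{b\Omega}\Le\rho(u)e^{-\phi}dS.
$$
By \eqref{MKH}, $E\le C_1(Q_\phi(u)+I)$. It suffices to show $I\le E/(2C_1)$, for then $\|u\|^2_\phi\le I\le Q_\phi(u)$. Let $\kappa=4C_1$. The set $\{\omega>\kappa\ell\}$ contributes at most $E/(4C_1)$ to $I$. We show that $Z=\{\omega\le\kappa\ell\}$ contributes $o(1)E$ as $\eps\to0$.

Since $\omega\gtrsim1/r$, we have $\ell\to\infty$ uniformly on $Z$. So $Z$ lies in the union of the sets $U'\cap\{d<s_0\}$, for a fixed small $s_0$. By \eqref{A} the contribution of $u-u'$ is $o(1)E$, and only $u'$ remains.

For $0\le s\le s_0$ put
\begin{gather*}
l=-\log(\eps+s),\qquad\phi_s=lm+\vartheta,\\
Z_s=U'\cap\{s<d<2s+\eps\}\cap\{\omega\le2\kappa l\}.
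\end{gather*}
Cover $Z_s$ by balls of radius $l^{-1/2}$, centered in $Z_s$, whose doubles have bounded overlap. At a center, $l\le r^{-3/2}$ gives $S\gtrsim r^{1/2}$. Hence $|z-p|\sim S$ and $S^{-2}=\omega r/S=o(l)$ there. It follows that $|\nabla^2\phi_s|\lesssim l$ on the double ball. On that ball, therefore, $\phi_s=2\Re f+O(1)$ with $f$ holomorphic and affine.

Let $\zeta$ be a cut-off adapted to the ball. The form $\zeta e^{-f}u'$ satisfies the boundary condition on the translate $\Omega-se$, which in $U$ is $\{d>s\}$. Points of $Z_s$ are within $\eps+s$ of its boundary. Apply \eqref{gest} and the unweighted \eqref{MKH} on the translate, and sum over the balls:
\begin{equation}
\label{slice}
\begin{split}
g(l)\int_{Z_s}|u'|^2e^{-\phi_s}\lesssim{}&\int_{U\cap\{d>s\}}\big(|\bar\nabla u|^2+l|u|^2\big)e^{-\phi_s}\\
&+\int_{U\cap\{d=s\}}\lambda(u)e^{-\phi_s}dS.
\end{split}
\end{equation}
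We integrate this against the measure $\pi$ on $[0,s_0]$ which is $ds/(\eps+s)$ plus a unit mass at $0$.

Put $\tau=(\eps+s)/(\eps+d)$. Where $d\geq s$ we have $e^{-\phi_s}\sim\tau^me^{-\phi}$ and $l=\ell+\log(1/\tau)+O(1)$. Since $m\geq1$ and $\int_{s\le d}\tau^{1/2}d\pi\le3$, the first term on the right of \eqref{slice} integrates to $O(E)$. So does the second, by \eqref{A} and the boundary term of $E$.

On the left, a point of $Z\cap U'$ lies in $Z_0$ if $d<\eps$, and in $Z_s$ for $d/2<s<d$ otherwise. These values of $s$ have $\pi$-measure $\gtrsim1$, and for them $\tau\sim1$. Thus
$$
\int_{Z\cap U'}g(\ell-C)|u'|^2e^{-\phi}\lesssim E.
$$
Since $g(\ell-C)/\ell\to\infty$ uniformly on $Z$, the lemma follows.
\end{proof}

We turn to the domain of Section~\ref{s2}. Let $\theta=-ih_z\,dz$, and define for real $f$ the twisted Hessian
$$
\He f(\xi)=\Le f(\xi)+2\Re\big(\theta(\xi)\,\overline{\di f\cdot\xi}\big)+f|\theta(\xi)|^2.
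$$
At the points over a given $z_0$ we have
\begin{equation}
\label{twist}
\He f=e^{-l}\Le(e^lf),
\end{equation}
where $l$ is a real affine function of $z$ with $\di l=\theta(z_0)$. At these points $\db(l-ih)=0$, which gives $\He\sigma=-th_{z\bar z}|dz|^2$. For $f=f(z)$ we have $\He f=\frac14\mathcal Pf\,|dz|^2$. Hence
\begin{equation}
\label{levi}
\He(\psi-\sigma)=\tfrac14(\mu+t\nu)|dz|^2,\qquad \tfrac12\mu\le\mu+t\nu\le\tfrac32\mu\quad\text{for }|t|\le5.
\end{equation}

\begin{Lem}
\label{l4}
The domain $\Omega$ of Section~\ref{s2} is smooth, bounded and pseudoconvex. It is strictly pseudoconvex where $\chi>0$ or $\mu>0$.
\end{Lem}
\begin{proof}
The choice of $M$ gives $\rho>0$ on $\{\chi=\frac14\}$ and $d\rho\neq0$ on $b\Omega$. For $0<\chi\le\frac14$ and $a=\chi^{-2}\di\chi\cdot\xi$,
$$
\Theta^{-1}\He\Theta(\xi)=\chi^{-2}\Le\chi(\xi)-2\chi|a|^2+|a+\theta(\xi)|^2\geq8|\xi|^2-|\theta(\xi)|^2\geq|\xi|^2.
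$$
On complex tangent vectors to $b\Omega$ we have $\Le\rho=\He\rho$. Now use \eqref{levi}.
\end{proof}

On $b\Omega\cap\{\chi\le0\}$ we have $w=(t+i\psi)e^{ih}$, and we use $(z,t)$ as coordinates. Solving $\bar Lw=0$, we find the tangential $(1,0)$ field $L=\frac12(X-iY)$ with
\begin{equation}
\label{XY}
\begin{gathered}
X=\di_x+(\psi_y+h_x\psi+h_yt)\di_t,\qquad Y=\di_y+(-\psi_x+h_y\psi-h_xt)\di_t,\\
[X,Y]=-(\mu+t\nu)\di_t.
\end{gathered}
\end{equation}
We extend $X$ and $Y$ to all $t\in\R$ by these formulas. A path in the $z$ variable lifts to curves tangent to the span of $X$ and $Y$. The lifts define an affine map $T$ of the $t$-line, with $\log T'=\int(h_y\,dx-h_x\,dy)$. For a loop, $T$ is called its holonomy. If $T_j(t)=a_jt+c_j$, then
\begin{equation}
\label{comm}
T_1T_2T_1^{-1}T_2^{-1}(t)=t+(a_1-1)c_2-(a_2-1)c_1.
\end{equation}
A \emph{lasso} around a hole of generation $k$ is a loop in three parts: a segment of length at most $2/k$, a positively oriented circle in the collar which surrounds the hole, and the segment reversed.

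\begin{Lem}
\label{l5}
A lasso around a hole of generation $k$ and mass $b$ has holonomy $t\mapsto t-b(\alpha+\beta t)$. As $k\to\infty$, uniformly, $(\alpha,\beta)\to(1,0)$ for holes of the first kind and $(\alpha,\beta)\to(10,1)$ for holes of the second kind.
\end{Lem}
\begin{proof}
The other holes which meet the collar have generation at least $k+3$. Their total mass is $O(k^72^{-m_{k+3}})$. This is $o(b)$, because $b\geq2^{-m_k-n_k^2}$ and $m_{k+3}\geq m_k+3(m_{k+1}-m_k)$.

Sweep out the disc $B$ bounded by the circle, once, by circles tangent to it at the end of the segment. In a family of based loops, the derivative of the holonomy is the integral of the curvature $[X,Y]$ transported to the base point. Here the transport is an affine map within $O(1/k)$ of the identity, so it changes the two coefficients of $(\mu+t\nu)\di_t$ by $O(\mu/k)$. The holonomy is therefore $t\mapsto t-\int_B\mu-t\int_B\nu$, up to errors $O(b/k+b^2)$ in its coefficients.
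\end{proof}

\section{Proof of Theorem~\ref{t1}, Theorem~\ref{t2} and Theorem~\ref{t3}}
\label{s4}
\noindent
{\it Conventions.}\hskip0.2cm The three proofs are independent of one another, and notation introduced in one of them is local to it. The ``mass'' of $u$ on a set is the integral of $|u|^2$ over that set.

\begin{proof}[Proof of Theorem~\ref{t1}]
We may assume that $g$ is unbounded. We first choose an increasing diffeomorphism $F$ of $(0,\infty)$ such that
\begin{equation}
\label{F}
\begin{gathered}
F'(s)\to\infty\ \text{ and }\ g(3F(s))\lesssim s\ \text{ as }s\to\infty,\\
F^{(j)}\text{ is bounded for each }j\geq2.
\end{gathered}
\end{equation}
To do so, take $s_1\ge1$ and $s_{j+1}\geq s_j+1$ with $g(3(j+1)s)\le s$ for $s\geq s_j$. Put $F(0)=0$ and $F'(s)=1+\sum_j\zeta(s-s_j)$, where $\zeta$ is a smooth nondecreasing step from $0$ on $s\le0$ to $1$ on $s\geq1$. Then $F(s)\le(j+1)s$ on $[s_j,s_{j+1}]$, and \eqref{F} follows. The inverse $G=F^{-1}$ satisfies $G'\to0$ and $|G''|\lesssim(G')^3$.

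By \cite{DF77a}, $D$ has a smooth defining function $\rho$ such that $-(-\rho)^\eta$ is plurisubharmonic on $D$ for some $\eta\in(0,1)$. For $\ell=-\log(-\rho)$ this reads $\Le\ell(\xi)\geq\eta|\di\ell\cdot\xi|^2$. From now on $G$, $G'$, $G''$ are evaluated at $\ell(z)$. Multiplying $\rho$ by a small constant, we obtain on $D$
$$
G\geq1,\qquad G'\le\eta/8,\qquad|G''|\le\eta G'/2,\qquad g(3\ell)\lesssim G.
$$
We define $\varphi=(1+|z|^2)G$. Then
\begin{equation}
\label{hess}
\begin{split}
\Le\varphi(\xi)&\geq G|\xi|^2-2|z||\xi|G'|\di\ell\cdot\xi|+\tfrac\eta2(1+|z|^2)G'|\di\ell\cdot\xi|^2\\
&\geq\tfrac12G|\xi|^2+\tfrac\eta4G'|\di\ell\cdot\xi|^2.
\end{split}
\end{equation}
In particular $\varphi$ is plurisubharmonic, so $\Omega$ is pseudoconvex. It also follows that $|\di\varphi\cdot\xi|^2\lesssim G\,\Le\varphi(\xi)$.

Next we check that $\Omega$ is smooth. Its closure lies in $\{|w|<1\}$, where $\Omega$ is given by
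$$
\rho(z)+\Phi(z,w)<0,\qquad\Phi=\exp\Big(-F\Big(\frac{\log|w|^{-2}}{1+|z|^2}\Big)\Big),\qquad\Phi(z,0)=0.
$$
By \eqref{F}, $\Phi$ vanishes faster than any power of $|w|$, and its derivatives of order $j$ are $O(|w|^{-j-1}\Phi)$ as $w\to0$. So $\Phi$ is smooth, and flat along $w=0$. At boundary points with $w=0$ the differential of $\rho+\Phi$ is $d\rho\ne0$. At the others $\di_w\Phi\neq0$. This gives smoothness and transversality.

We now show that $w$ is a multiplier. Let $\beta=|w|^2e^\varphi$, so that $0\le\beta<1$ on $\Omega$. For $(\xi,\xi_n)\in\C^{n-1}\times\C$,
$$
\Le\beta(\xi,\xi_n)=e^\varphi|\xi_n+w\,\di\varphi\cdot\xi|^2+\beta\,\Le\varphi(\xi).
$$
Since $G\le\varphi$, we have
$$
G|\xi_n|^2\lesssim G|\xi_n+w\,\di\varphi\cdot\xi|^2+G^2e^{-\varphi}\beta\,\Le\varphi(\xi)\lesssim\Le\beta(\xi,\xi_n).
$$
Together with \eqref{hess}, this gives $\Le\beta\gtrsim\beta G(|\xi|^2+|\xi_n|^2)$. So $b\Omega$ is strictly pseudoconvex where $w\neq0$. Lemma~\ref{l1}, applied to $b=-\sqrt{1-\beta}$, yields
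\begin{equation}
\label{mult}
\int_\Omega Ge^\varphi|wu|^2\le\int_\Omega\frac{\beta G}{\sqrt{1-\beta}}|u|^2\lesssim Q(u).
\end{equation}

We remove the factor $w$. Apply Lemma~\ref{l2} to the coefficients of $u$ on each fiber, where $R^2=e^{-\varphi(z)}$. Multiply by $G$, which is constant on the fiber, and integrate over $D$:
\begin{equation}
\label{net}
\int_\Omega G|u|^2\lesssim\int_\Omega Ge^\varphi|wu|^2+\int_\Omega Ge^{-\varphi}|\di_{\bar w}u|^2\lesssim Q(u).
\end{equation}

It remains to compare the weights in \eqref{mult} and \eqref{net} with $g(\log\frac1\delta)$ for small $\delta$. Where $\delta\geq|\rho|^3$, we have $g(\log\frac1\delta)\le g(3\ell)\lesssim G$. Suppose that $\delta<|\rho|^3$. Then $|\rho|$ keeps the same size along the segment to a nearest boundary point, and $\beta=1$ at that point. Since $\varphi=o(\ell)$, we have $|\nabla\beta|\lesssim e^{\varphi/2}+|\nabla\varphi|\lesssim|\rho|^{-1}$ on $\Omega$. Hence $1-\beta\lesssim\delta^{2/3}$, and
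$$
\frac{\beta G}{\sqrt{1-\beta}}\gtrsim\delta^{-1/3}\gtrsim g\Big(\log\frac1\delta\Big).
$$
Thus \eqref{gest} follows from \eqref{mult} and \eqref{net}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c1}]
By \cite{DF77b} there is a smooth bounded pseudoconvex $D\subset\C^2$ of index less than $\eta$ whose closure has no Stein neighborhood basis. Apply Theorem~\ref{t1} $n-2$ times. A Stein neighborhood basis of $\bar\Omega$ would restrict to one of $\bar D$. By transversality, a defining function of $\Omega$ restricts to one of $D$, so the index of $\Omega$ is at most that of $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
Given $M$, take $m=c_M-M|z|^2$, with the constant $c_M$ so large that $m\geq1$ on $\bar\Omega$. We keep the notation of Lemma~\ref{l3}. Let $K$ be the Bergman kernel, on the diagonal, for the weight $e^{-m\ell}$. Let $p=p_0-\eps e$ with $p_0\in b\Omega\cap\bar U'$. We claim that, for small $\eps$ and uniformly in $p_0$,
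\begin{equation}
\label{K}
\eps^{7-m(p)}\le K(p)\le\eps^{-2n-1-m(p)}.
\end{equation}
A ball $B$ of center $p$ and radius $c\eps$ lies in $\Omega$, and $e^{-m\ell}\sim\eps^{m(p)}$ on $B$. The mean value inequality gives the upper bound.

For the lower bound, take a cut-off $\zeta$ in $B$ which equals $1$ on the ball of half the radius. By Lemma~\ref{l3} and the usual duality argument, there is $v$ with $\db v=\db\zeta$ and
$$
\|v\|_\phi^2\le\|\db\zeta\|^2_\phi\lesssim\eps^{m(p)-6}.
$$
On $\{|z-p|<\eps^2\}$ the function $v$ is holomorphic and $e^{-\phi}\sim\eps^{m(p)-4n-8}$. Hence $|v(p)|^2\lesssim\eps^2$. On all of $\Omega$ we have $\vartheta\le C|\log\eps|^{2/3}$. So the holomorphic function $f=\zeta-v$ satisfies $|f(p)|\geq\frac12$ and $\int|f|^2e^{-m\ell}\le\eps^{m(p)-6-o(1)}$. This proves \eqref{K}.

Now put
$$
\lambda(z)=\frac{\log K(z-\eps e)}{|\log\eps|}-m(z).
$$
This function is smooth near $b\Omega\cap\bar U'$. Its complex Hessian is at least $M$, because $\log K$ is plurisubharmonic. By \eqref{K} it takes values in $[-8,2n+2]$ near that set, and these bounds do not depend on $M$. So each compact set $b\Omega\cap\bar U'$ has property (P). A finite union of compact sets with (P) has (P) by \cite{Si87}, and \eqref{P} follows.
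\end{proof}

\begin{proof}[Proof of Theorem~\ref{t3}]
By Lemma~\ref{l4}, three assertions remain. Let $K=\{|x|<4,\ \mu=0\}$ be the complement of the holes.

\vskip0.2cm
\noindent
(a) {\it Compactness.} We use the theorem of Matheos \cite{M97}, as stated in \cite[Section 2.1]{CF05}: on a smooth bounded pseudoconvex domain in $\C^2$, $N_1$ is compact if and only if, for every $\eps>0$,
$$
\|u\|^2\le\eps\big(\|Lu\|^2+\|\bar Lu\|^2\big)+C_\eps\|u\|^2_{-1},\qquad u\in C^\infty(b\Omega).
$$
Here $L$ spans the tangential $(1,0)$ vectors. So we take a sequence of functions $u$ which tends to $0$ in $W^{-1}(b\Omega)$, with $\|u\|+\|Lu\|+\|\bar Lu\|$ bounded. We have to show that it tends to $0$ in $L^2$.

On compact sets of strictly pseudoconvex points this follows from the $\frac12$-subelliptic estimate. On $b\Omega\cap\{\chi=0\}$ we have $X^2\chi\geq1$ by \eqref{XY}, since $h-x$ and $\psi$ are small. In a flow box, an integral curve of $X$ thus spends time $O(\sqrt\eps)$ in $\{|\chi|<\eps\}$. By the one-dimensional Sobolev inequality, the mass of $u$ on this layer is $O(\sqrt\eps)$. After a cut-off, we may therefore assume that the sequence is supported in a fixed compact subset of $\{\chi<0\}$.

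We regard $u$ as a function on $\{|x|<4\}\times\R$. For $v$ smooth and rapidly decreasing in $t$, put
$$
f_v(z)=\|v(z,\cdot)\|_{L^2(\R)},\qquad E_v=f_v+f_{Xv}+f_{Yv}.
$$
Then $|\nabla f_v|\lesssim E_v$. The embedding $W^1\subset L^4$ gives, for any measurable set $Z$ in the $z$ variable,
\begin{equation}
\label{small}
\int_Zf_v^2\lesssim|Z|^{1/2}\int E_v^2.
\end{equation}
Hence the mass of $u$ over $\{0<\mu<\eps\}$ is uniformly small with $\eps$. The points over $\{\mu\geq\eps\}$ are strictly pseudoconvex. Only the mass over $K$ is left.

We claim that if $v$ has its $t$-frequencies in $2^{N-1}\le|\tau|\le2^{N+1}$, then
\begin{equation}
\label{dyadic}
\int_Kf_v^2\le\eps_N\int E_v^2,\qquad\text{where $\eps_N\to0$ as $N\to\infty$.}
\end{equation}
Write $N=2m_k+i+n_kj$ with $0\le i,j<n_k$. Each free square $\Sigma$ of generation $k$ contains a hole of each kind such that the product of the two masses is $2^{-N}$. Take $z\in\Sigma$, and points $z_1,z_2$ in the two collars at distance at least $d_k/2$ from the centers. Let $\Gamma_1,\Gamma_2$ be the lassos based at $z$ whose circles are concentric with the holes and start at $z_1,z_2$.

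By Lemma~\ref{l5} and \eqref{comm}, the commutator of these loops has as holonomy the translation by some $c$ with $|c|=2^{-N}(1+o(1))$. For the frequencies of $v$ we then have $|e^{ic\tau}-1|\gtrsim1$. Plancherel's theorem and integration along the lifts give
$$
f_v(z)\lesssim\|v(z,\cdot+c)-v(z,\cdot)\|_{L^2(\R)}\lesssim\int_{\Gamma_1}E_v+\int_{\Gamma_2}E_v.
$$
We average in $z$, $z_1$ and $z_2$. Let $p$ be the center of one of the two holes. Its circle contributes at most a constant times
$$
d_k^{-1}\int_{|z'-p|<d_k}E_v\lesssim\|E_v\|_{L^2(\Sigma)}.
$$
Its segment contributes at most a constant times
$$
\int_\Sigma\frac{E_v(z')}{|z'-p|+d_k}\lesssim\sqrt{\log k}\,\|E_v\|_{L^2(\Sigma)},
$$
as one sees from polar coordinates at the end of the segment. This bounds the mean of $f_v$ on $\Sigma$. By Poincar\'e's inequality,
$$
\int_\Sigma f_v^2\lesssim k^{-2}\log k\int_\Sigma E_v^2.
$$
In a square which is not free, $K$ has density less than $\frac12$. By Lebesgue's density theorem, the part of $K$ lying in such squares has measure tending to $0$ as $k\to\infty$. We apply \eqref{small} to this part, and \eqref{dyadic} follows.

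Let $u_N=\zeta(2^{-N}D_t)u$ be a dyadic decomposition with $\sum\zeta(2^{-N}\tau)^2=1$. The coefficients in \eqref{XY} are affine in $t$, so the commutators of $X,Y$ with $\zeta(2^{-N}D_t)$ are bounded functions of $z$ times multipliers of the same type. Thus $\sum_N\int E_{u_N}^2\lesssim\int E_u^2$. By \eqref{dyadic}, the terms with $N\geq N_0$ contribute to the mass over $K$ an amount which is uniformly small for large $N_0$. For fixed $N_0$, the part of $u$ with frequencies $|\tau|\lesssim2^{N_0}$ is bounded in $W^1$, decays uniformly in $t$, and tends weakly to $0$. By Rellich's lemma it tends to $0$ in $L^2$. This proves compactness.

\vskip0.2cm
\noindent
(b) {\it Stein neighborhoods.} Consider the function and the box
$$
H=1+\cos x-\sqrt{9t^2+\tfrac1{16}}+A\sigma^2,\qquad\mathcal B=\{|x|\le\pi,\ |t|\le1,\ |\sigma|\le\sigma_0\}.
$$
Suppose for a moment that $h=x$. Then \eqref{twist} holds with $l=y$. In the local holomorphic coordinates $z$ and $w'=we^{-iz}$,
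$$
e^yH=e^y(1+\cos x)-\sqrt{9(\Re w')^2+\tfrac1{16}e^{2y}}+Ae^{-y}(\Im w')^2.
$$
The $z$-Laplacian of the first two terms is at least $e^y/2$. On $\{\sigma=0\}$ the complex Hessian of the last term is $\frac A2e^{-y}|dw'|^2$. So we can fix $A$ large, and then $\sigma_0<1$ with $A\sigma_0^2<\frac14$, such that $\He H$ is positive definite on $\mathcal B$. By continuity, $\He H\geq c_0>0$ on $\mathcal B$ for our actual $h$, uniformly for large $k_0$. We also have $H<2$ on $\mathcal B$, and $H<0$ on the faces $|x|=\pi$ and $|t|=1$. We may assume $|\psi|<\sigma_0/2$. Note that $\rho=\psi-\sigma$ on $\mathcal B$.

Let $\gamma(z)=\zeta(z)(\log\frac1{|z|}-|z|^{1/2})\geq0$, where $\zeta$ is a cut-off supported in $|z|<\frac14$ and equal to $1$ near $0$. Near $0$, the term $\Delta\gamma=-\frac14|z|^{-3/2}$ dominates the lower order terms of $\mathcal P$. Hence $\mathcal P(\gamma(\cdot-p))\le C$ away from $p$. For $J\le\infty$ put
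$$
\gamma_J=\sum_{k_0\le k\le J}\ \sum_p3k^{-9}\gamma(\cdot-p),
$$
where $p$ runs over the centers of generation $k$. Then $\gamma_J>2$ on the holes of generation at most $J$. The sum of all the coefficients is $O(1/k_0)$. So for large $k_0$ and finite $J$ we have $\He(H-\gamma_J)\geq c_0/2$ on $\mathcal B$ away from the poles. Moreover $\gamma_\infty$ is small in $L^1$, so there is $z_*$ with $|\Re z_*|<1$ and $\gamma_\infty(z_*)<\frac14$.

Let $p_*\in\mathcal B$ be the point with $z=z_*$, $t=0$ and $\rho=\sigma_0/8$. It lies outside $\bar\Omega$, and $H-\gamma_J\geq1$ at $p_*$. We claim that $p_*$ belongs to every pseudoconvex neighborhood of $\bar\Omega$.

If not, there is a smooth strictly pseudoconvex $\Omega'\supset\bar\Omega$ which omits $p_*$. On the compact set $\mathcal B\setminus\Omega'$ we have $\rho\geq\rho_1$ for some $\rho_1>0$. The maximum $\Lambda$ of $(H-\gamma_J)/\rho$ on this set satisfies
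$$
8/\sigma_0\le\Lambda\le2/\rho_1.
$$
Let it be attained at $p_1$. This point is not on the face $\sigma=\sigma_0$, which lies in $\Omega$. It is not on the face $\sigma=-\sigma_0$, where the quotient is less than $4/\sigma_0$. It is neither on the other faces nor over a hole of generation at most $J$, because the quotient is negative there. Outside these holes, $\mu\to0$ uniformly as $J\to\infty$. So for a large finite $J$, \eqref{levi} shows that $\He(H-\gamma_J-\Lambda\rho)$ is positive definite at $p_1$.

By \eqref{twist}, the function $e^l(H-\gamma_J-\Lambda\rho)$ is strictly plurisubharmonic near $p_1$. It vanishes at $p_1$ and is nonpositive nearby outside $\Omega'$. But there is a germ of smooth complex curve through $p_1$ which stays outside $\Omega'$; if $p_1\in b\Omega'$, take the zero set of the Levi polynomial. On this curve the maximum principle is violated. This proves the claim.

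\vskip0.2cm
\noindent
(c) {\it The index.} Suppose that the index is $1$. Then for $\eta$ arbitrarily close to $1$ there is a smooth $\varphi=\varphi_\eta$ such that $\ell=-\log(-\rho e^\varphi)$ satisfies $\Le\ell(\xi)\geq\eta|\di\ell\cdot\xi|^2$ near $b\Omega$. Put $s=\eta/(1-\eta)$. We first derive the boundary form of this inequality, which is known in general (see \cite[Section 3]{LS22}).

Fix $z\in K$ and work in $\{\chi<0\}$. By \eqref{twist} and \eqref{levi}, $\tilde\rho=e^l\rho$ has zero complex Hessian at the points over $z$. With $a=\di\tilde\rho\cdot\xi/\tilde\rho$, the inequality becomes
$$
|a|^2-\Le\varphi(\xi)\geq\eta\,|a+\di\varphi\cdot\xi-\theta(\xi)|^2.
$$
Let the point tend to $b\Omega$ along the fiber. We can let $\xi\to L$ while keeping $a$ equal to the boundary value of $s(L\varphi-\theta(L))$. Since $\eta(1+s)^2-s^2=s$, we get $\Le\varphi(L)\le-s|L\varphi-\theta(L)|^2$. Over $K$ we have $[L,\bar L]=0$, so $\Le\varphi(L)=\frac14(X^2+Y^2)\varphi$. In terms of $V=(X\varphi+h_y,\ Y\varphi-h_x)$, this reads
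\begin{equation}
\label{V}
s|V|^2\le-(XV_1+YV_2)\qquad\text{over }K.
\end{equation}

For each hole let $v_p$ be the logarithmic cut-off which is $1$ on the hole and $0$ outside the concentric disc of radius $\sqrt{r_k}$. Then $\|v_p\|^2_{W^1}\lesssim k^{-9}$, and these numbers are summable over all holes. So $v=\zeta(x,t)(1-\sup_pv_p)$ is bounded and lies in $W^1$. Here $\zeta$ is a cut-off supported in $\{x^2+t^2<12\}$ and equal to $1$ for $|x|,|t|\le2$. Since $v$ vanishes over the holes, we may multiply \eqref{V} by $v^2$ and integrate by parts. This gives $s\|vV\|^2\lesssim\|vV\|\,\|v\|_{W^1}$, and hence
\begin{equation}
\label{V0}
\|vV\|\to0\qquad\text{as }\eta\to1.
\end{equation}

Take a hole of the first kind and of generation $k_0$ in $\{|x|<1\}$. Let $\Gamma_2$ be the concentric circle of radius $d_{k_0}/2$. Let $\Gamma_1$ be the loop $x=\text{const}$ through its base point, with $y$ increasing. Translate both loops by a common vector of length less than $d_{k_0}/4$. The vectors for which the translates meet one of the discs of radii $\sqrt{r_k}$ fill an area $O(\sum k^7\sqrt{r_k})=o(d_{k_0}^2)$. By \eqref{V0} and Fubini's theorem, there are a translate and a sequence $\eta\to1$ for which
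$$
\int_{\Gamma_1\cup\Gamma_2}\int_{|t|\le2}|V|\,dt\,|dz|\to0.
$$

The holonomy of $\Gamma_1$ is $T_1(t)=a_1t+c_1$, with $a_1$ close to $e^{-1}$ and $c_1$ small. By Lemma~\ref{l5} and \eqref{comm}, the commutator of $\Gamma_1$ and $\Gamma_2$ has as holonomy the translation by a small $c\neq0$. For both of these loops, the lifts which start in $|t|\le\frac12$ stay in $|t|\le2$. The integral of $V_1\,dx+V_2\,dy$ along the lift of a loop with holonomy $T$ is $\varphi(Tt)-\varphi(t)+\log T'$, where $\varphi$ is restricted to the fiber over the base point. Therefore, in $L^1(-\frac12,\frac12)$,
\begin{equation}
\label{cob}
\varphi(t+c)-\varphi(t)\to0,\qquad\varphi(T_1t)-\varphi(t)\to-\log a_1\neq0.
\end{equation}

Let $\pi_0$ be the uniform probability measure on $[0,|c|]$. By the first limit, the oscillation of $t\mapsto\int\varphi(t+\cdot)\,d\pi_0$ on $[-\frac14,\frac14]$ tends to $0$. Let $\pi$ be the convolution of $\pi_0$ with the uniform probability measure on $[0,|c|/a_1]$. Both $\pi$ and its image under $T_1$ are averages of small translates of $\pi_0$. Hence $\int(\varphi\circ T_1-\varphi)\,d\pi\to0$. As $\pi$ has a bounded density, this contradicts the second limit in \eqref{cob}. So the index is less than $1$.
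\end{proof}

\begin{thebibliography}{99}
\bibitem{M97} P.~Matheos, \emph{A Hartogs domain with no analytic discs in the boundary for which the $\db$-Neumann problem is not compact}, preprint, UCLA, 1997.
\end{thebibliography}

\end{document}
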